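# Komlós–Major–Tusnády rates for expanding maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cuny and Merlevède proved an almost sure invariance principle for piecewise monotone $L^p$ observables of uniformly expanding interval maps, for $2<p\le4$, with error $n^{1/p}$ times logarithmic factors. Under the same hypotheses we obtain the error $o(n^{1/p})$ for every $p>2$. For vector-valued observables of bounded variation we obtain $O(\log n)$. Both rates are optimal. The logarithmic rate holds under a general spectral condition. In particular it holds for Hölder observables of nonuniformly expanding maps with exponential tails, as conjectured by Cuny, Dedecker, Korepanov and Merlevède.

## 1. Introduction

Let $T$ preserve a probability $\nu$ on a standard Borel space $X$. Let $K$ be the transfer operator, defined by $\nu(g\cdot h\circ T)=\nu(Kg\cdot h)$, and put $S_nf=\sum_{i<n}f\circ T^i$. Let $(Y_i)_{i\ge0}$ be the stationary Markov chain with kernel $K$. It is the time reversal of the dynamics, so $Y_{i-1}=TY_i$ a.s.

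A function $f:X\to\mathbb R^d$ satisfies the *almost sure invariance principle* (ASIP) with rate $O(a_n)$ if $\Sigma=\lim n^{-1}\operatorname{Cov}(S_nf)$ exists and, on an extension of the probability space, there are i.i.d. $N(0,\Sigma)$ vectors $Z_i$ with
$$E_n:=\max_{k\le n}\Big|\sum_{i<k}\big(f\circ T^i-\nu(f)-Z_i\big)\Big|=O(a_n)\quad\text{a.s.}$$
Rates $o(a_n)$ are defined in the same way. The ASIP *for the chain* is the same statement with $f(Y_{i+1})$ in place of $f\circ T^i$.

When $X=[0,1]$, let $\operatorname{var}g$ be the infimum of the total variations of the $\nu$-versions of $g$. Our only assumption on an interval map is
$$\operatorname{var}(K^ng)\le C\rho^n\operatorname{var}g\qquad(n\ge0),\quad\text{for some }\rho\in(0,1).\tag{G}$$

The uniformly expanding maps of [CM, Definition 3.1] satisfy (G). Indeed, their Lebesgue transfer operator $P$ has a spectral gap on BV [Ry, Br]. Moreover $K^ng=h^{-1}1_{h>0}P^n(hg)$, where the invariant density $h$ and $h^{-1}1_{h>0}$ both have bounded variation.

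As in [CM], we write $f\in\mathrm{Mon}^c_p$ if, for some $B$, $f$ is an $L^p(\nu)$-limit of finite sums $\sum a_\ell g_\ell$ with $\sum|a_\ell|\le1$. Here each $g_\ell$ is monotone on an interval, null elsewhere, and has $\|g_\ell\|_p\le B$.

### Previous results

For i.i.d. variables, the optimal rates are $o(n^{1/p})$ under a $p$-th moment and $O(\log n)$ under an exponential moment [KMT, Ma]. The best results I know of for dependent sequences of the present kind are as follows.

* For uniformly expanding maps and $f\in\mathrm{Mon}_p^c$, Cuny and Merlevède [CM, Theorem 3.4] obtain $o(n^{1/p}(\log n)^{1-2/p})$ for $2<p<4$, and $O(n^{1/4}(\log n)^{1/2}(\log\log n)^{1/4})$ for $p=4$. The case $p=2$ is treated in [DGM].
* Berkes, Liu and Wu [BLW] obtain $o(n^{1/p})$ for functions of i.i.d. sequences; see also [CDM] and, for vectors, [KW]. These results require a representation by independent innovations and quantitative bounds on coupling coefficients. Neither is assumed here.
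* For real Hölder observables of nonuniformly expanding maps with exponential tails, Korepanov [Ko] obtained $o(n^\epsilon)$. Cuny, Dedecker, Korepanov and Merlevède improved this to $O((\log n)^2)$. They conjectured $O(\log n)$, for the doubling map and for the whole class [CDKM, Theorem 1.6 and Remark 1.7].
* For bounded vector-valued observables under spectral assumptions, Gouëzel [Go] obtains $o(n^{1/4+\epsilon})$.
* Merlevède and Rio [MR] obtain $O(\log n)$ for bounded functionals of irreducible geometrically ergodic Markov chains. The chain of an expanding map is not irreducible.

### New results

**Theorem 1.** *Assume* (G). *The following hold both for the map and for the chain.*

*(a) For every $p>2$, every $f\in\mathrm{Mon}^c_p$ satisfies the ASIP with rate $o(n^{1/p})$.*

*(b) Every $f:[0,1]\to\mathbb R^d$ of bounded variation satisfies the ASIP with rate $O(\log n)$.*

Part (b) is a case of a general theorem. For $z\in\mathbb C^d$, with $z\cdot w=\sum z_kw_k$, put
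$$u_n(z)=K^n(e^{z\cdot S_nf}),\qquad \varphi_n(z)=\nu(e^{z\cdot S_nf})=\nu(u_n(z)).$$

**Theorem 2.** *Let $(X,\nu,T)$ be any system as above and let $f:X\to\mathbb R^d$. Suppose there are $\delta,C>0$, $\theta\in(0,1)$ and a holomorphic function $\lambda$ on $\{|z|<\delta\}$ such that $e^{z\cdot S_nf}\in L^1$ and*
$$\|u_{n+1}(z)-\lambda(z)u_n(z)\|_1\le C\theta^n\qquad(n\ge0,\ |z|<\delta).\tag{H}$$
*Then $f$ satisfies the ASIP with rate $O(\log n)$, for the map and for the chain. Moreover, for every $B\ge1$ and $n\ge2$ there is a coupling with $\mathbb P(E_n>C_B\log n)\le C_Bn^{-B}$.*

**Corollary 3.** *Let $T$ be nonuniformly expanding in the sense of [CDKM, §2.1], with exponential return time tails. Then every Hölder $f:X\to\mathbb R^d$ satisfies the ASIP with rate $O(\log n)$.*

Section 6 shows that these rates cannot be improved.

### Method

We do not use martingale embeddings, and we do not discard gaps between blocks. Instead we carry an auxiliary variable $V_k$ along the orbit and arrange that, with high probability,
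$$V_{k-1}+(\text{sum over the $k$-th block})=\xi_k+V_k,$$
where the $\xi_k$ are exactly i.i.d. The errors then telescope, and known theorems for independent variables apply.

Smoothing in order to turn characteristic function estimates into couplings is an idea from [BP, Go]. Reduction to independent variables by regeneration is used in [MR]. The truncation of monotone components follows [DGM, CM].

Constants $C,c>0$ may change from line to line. They never depend on the scale parameters $n,L,M,j$.

## 2. Approximate regeneration

Write $S_n=S_nf$. All auxiliary variables are drawn from regular conditional laws using fresh independent randomness.

**Lemma 4.** *Let $N,L,m\ge1$ be integers, let $s,D>0$, and let $\mu$ be a probability on $\mathbb R^d$ with characteristic function $\hat\mu$. Take independent $x\sim\nu$, $U\sim N(0,s^2I)$ and $\xi\sim\mu$, and set*
$$\begin{aligned}\varepsilon={}&D^d\int_{\mathbb R^d} e^{-s^2|t|^2/2}\,\|u_{N+L}(it)-\hat\mu(t)u_N(it)\|_1\,dt\\&+\mathbb P(|U+S_{N+L}|>D)+\mathbb P(|U+S_N+\xi|>D).\end{aligned}$$
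*On an extension of $(X,\nu)$ there are i.i.d. $\xi_1,\dots,\xi_m\sim\mu$, jointly independent of $T^{mL}x$, such that for all $a>0$*
$$\mathbb P\Big(\max_{k\le m}\Big|S_{kL}-\sum_{i\le k}\xi_i\Big|>2a\Big)\le m\varepsilon+(m+1)\,\mathbb P(|U+S_N|>a).$$

*Proof.* Let $\pi$, $\mathsf P$, $\mathsf Q$ be the respective laws of
$$(U+S_N,\,T^Nx),\qquad(U+S_{N+L},\,T^{N+L}x),\qquad(U+S_N+\xi,\,T^Nx).$$
All three have second marginal $\nu$.

We have $u_n(it)(y)=\mathbb E(e^{it\cdot S_n}\mid T^nx=y)$. So under $\mathsf P$ and $\mathsf Q$, the conditional characteristic functions of the first coordinate given the second are
$$e^{-s^2|t|^2/2}u_{N+L}(it)\qquad\text{and}\qquad e^{-s^2|t|^2/2}\hat\mu(t)u_N(it).$$
Apply Fourier inversion and integrate the difference of the densities over $\{|w|\le D\}\times X$. Adding the masses outside this set shows that the total variation distance between $\mathsf P$ and $\mathsf Q$ is at most $\varepsilon$.

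We now describe one step. Suppose $(V,y)\sim\pi$. Put $A=V+S_L(y)$ and $y'=T^Ly$, so that $(A,y')\sim\mathsf P$. By maximal coupling conditionally on $y'$, draw $A'$ with $(A',y')\sim\mathsf Q$ and $\mathbb P(A\ne A')\le\varepsilon$. The law $\mathsf Q$ is the image of $\pi\otimes\mu$ under $((v,y),w)\mapsto(v+w,y)$. Disintegrating over this map, draw $(V',\xi')$ such that
$$((V',y'),\xi')\sim\pi\otimes\mu,\qquad V'+\xi'=A'.$$

Draw $V_0$ so that $(V_0,x)\sim\pi$. Obtain $(V_k,\xi_k)$ by applying the step to $(V_{k-1},T^{(k-1)L}x)$. The step uses only this pair and fresh randomness, so by induction
$$((V_k,T^{kL}x),\xi_1,\dots,\xi_k)\sim\pi\otimes\mu^{\otimes k}.$$
Outside an event of probability at most $m\varepsilon$, we have $A=A'$ at every step. Then $S_{kL}-\sum_{i\le k}\xi_i=V_k-V_0$ for all $k\le m$. Each $V_k$ has the law of $U+S_N$. ∎

Let $f$ be centered. A *block coupling of length $n$* is a family of i.i.d. $N(0,\Sigma)$ vectors $Z_0,\dots,Z_{n-1}$ which are functions of $x$ and an independent uniform variable, and which are jointly independent of $T^nx$. Its *error* is $E_n$.

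Anything constructed from the $\xi_i$ of Lemma 4 and fresh randomness is independent of $T^{mL}x$. This is how we will obtain block couplings.

**Lemma 5.** *Given block couplings of lengths $n_j$ with errors $\Delta_j$, put $t_j=n_1+\dots+n_j$. There are an infinite i.i.d. $N(0,\Sigma)$ sequence and variables $\Delta_j'$ distributed as $\Delta_j$ such that $E_{t_J}\le2\sum_{j\le J}\Delta'_j$ for all $J$. The same holds for the chain.*

*Proof.* Apply the $j$-th coupling at the point $T^{t_{j-1}}x$, with a fresh uniform variable $\omega_j$. The resulting Gaussian block is independent of $(T^{t_j}x,\omega_{j+1},\omega_{j+2},\dots)$, which determines all later blocks. Hence the blocks are independent, and we concatenate them.

For the chain, apply the $j$-th coupling at $Y_{t_j}$ and reverse the order within the block. This at most doubles its error. The block is independent of $(Y_{t_{j-1}},\omega_1,\dots,\omega_{j-1})$, which determines all earlier blocks. ∎

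## 3. Proof of Theorem 2

We would like to use Lemma 4 with $\hat\mu(t)=\lambda(it)^L$. This need not be a characteristic function. The following saddle point argument shows that near the origin it is exponentially close to one.

**Lemma 6.** *Let $\Psi$ be holomorphic near $0\in\mathbb C^d$ and real on $\mathbb R^d$, with $\Psi(z)=\frac14z\cdot z+O(|z|^3)$. There are $\delta,c>0$ such that, for all large $L$, some compactly supported probability $H_L$ satisfies*
$$\int e^{z\cdot w}H_L(dw)=e^{L\Psi(z)}\big(1+O(e^{-cL})\big)\quad\text{uniformly for }|z|\le\delta.$$

*Proof.* Choose $b>0$ such that $\|\Psi''(z)-\frac12I\|\le\frac14$ for $|z|\le30b$. In this ball, for real $y,t$,
$$\operatorname{Re}\Psi(y+it)\le\tfrac38|y|^2-\tfrac18|t|^2,\qquad\Psi(y)\ge0.\tag{1}$$
Let $\chi:\mathbb R^d\to[0,1]$ be smooth and even, equal to $1$ on $|t|\le12b$ and supported in $|t|\le24b$. For real $y$ with $|y|\le4b$, define the real Schwartz function
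$$q_y(w)=(2\pi)^{-d}\int\chi(t)\,e^{L\Psi(y+it)-it\cdot w}\,dt.$$

The function $e^{L\Psi(z)-z\cdot w}$ is holomorphic in $z=y+it$, so $\nabla_y$ acts on it as $-i\nabla_t$. Integration by parts gives
$$\nabla_y\big(e^{-y\cdot w}q_y(w)\big)=i(2\pi)^{-d}\int\nabla\chi(t)\,e^{L\Psi(y+it)-(y+it)\cdot w}\,dt.$$
By (1), $\operatorname{Re}\Psi\le-12b^2$ on the support of $\nabla\chi$. Hence, for $|y|,|y'|\le4b$,
$$|e^{-y\cdot w}q_y(w)-e^{-y'\cdot w}q_{y'}(w)|\le Ce^{-12b^2L}\max(e^{-y\cdot w},e^{-y'\cdot w}).\tag{2}$$

*Positivity.* Let $|w|\le bL$. The map $y\mapsto y-2(\nabla\Psi(y)-w/L)$ is a contraction of the real ball $|y|\le4b$ into itself. Let $y$ be its fixed point, so that $\nabla\Psi(y)=w/L$.

The quantity $\Psi(y+it)-\Psi(y)-it\cdot w/L$ has real part at most $-|t|^2/8$, and it equals $-\frac12t\cdot\Psi''(y)t+O(|t|^3)$. Rescaling $t$ by $\sqrt L$ gives, uniformly in $w$,
$$q_y(w)=e^{L\Psi(y)}(2\pi L)^{-d/2}\big((\det\Psi''(y))^{-1/2}+o(1)\big)\ge cL^{-d/2}.$$
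Since $|y\cdot w|\le4b^2L$, inequality (2) with $y'=0$ yields, for large $L$,
$$q_0(w)\ge cL^{-d/2}e^{-4b^2L}-Ce^{-8b^2L}>0.$$

*Tails.* Put $\delta_0=b/(4\sqrt d)$ and $\gamma=b^2/(6d)$. Let $|y|\le\delta_0$ and $|w|\ge bL$. Use (1) and (2) with $y'=y+bw/|w|$, which satisfies $|y'|\le4b/3$:
$$|q_y(w)|\le e^{-b|w|}|q_{y'}(w)|+Ce^{-12b^2L}\le Ce^{-b^2L/3}.$$
Repeated integration by parts also gives $|q_y(w)|\le CL^{d+1}e^{\delta_0^2L}|w|^{-d-1}$. Use the first bound for $|w|\le e^{\gamma L}$ and the second beyond. As $\delta_0^2\le\gamma/2$,
$$\int_{|w|\ge bL}|q_y(w)|\,dw\le Ce^{-\gamma L/3}.$$

*Conclusion.* For $|w|\le bL$ and $|y|\le\delta_0$, (2) gives $|e^{y\cdot w}q_0(w)-q_y(w)|\le Ce^{-11b^2L}$. So for $z=y+it$ with $|z|\le\delta_0$,
$$\int_{|w|\le bL}e^{z\cdot w}q_0(w)\,dw=\int e^{it\cdot w}q_y(w)\,dw+O(e^{-\gamma L/3})=e^{L\Psi(z)}+O(e^{-\gamma L/3}).$$
Taking $z=0$ shows that the positive measure $q_0(w)1_{|w|\le bL}\,dw$ has mass $1+O(e^{-\gamma L/3})$. Let $H_L$ be its normalization, and choose $\delta\le\delta_0$ so that $|\Psi|\le\gamma/6$ on $|z|\le\delta$. ∎

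We use the following published result. Let $\mathcal A_d(\alpha)$ be the class of laws on $\mathbb R^d$ whose log-Laplace transform $\psi$ is holomorphic on $|z|<1/\alpha$ and satisfies there
$$|\partial_u\partial_v^2\psi(z)|\le\alpha|u|\,(v\cdot\Gamma v)\qquad(u,v\in\mathbb R^d),$$
where $\Gamma$ is the covariance matrix of the law.

**Theorem GZ** (Götze and Zaitsev [GZ, Theorem 1.1], with $b^2=1/4$). *There are $\alpha_0,c,C>0$, depending only on $d$, with the following property. Let $0<\alpha\le\alpha_0$ and $m\ge3$. Let $\xi'_1,\dots,\xi'_m$ be i.i.d. and centered, with covariance $I$. Suppose that their law lies in $\mathcal A_d(\alpha)$ and has $N(0,I/4)$ as a convolution factor. Then they can be coupled with i.i.d. $N(0,I)$ vectors $G_i$ so that*
$$\mathbb E\exp\Big(\frac c\alpha\max_{k\le m}\Big|\sum_{i\le k}(\xi_i'-G_i)\Big|\Big)\le m^C.$$

We now prove Theorem 2, decreasing $\delta$ when necessary.

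**Step 1: normalization.** Subtracting $\nu(f)$ from $f$ preserves (H), with a smaller $\delta$ and a larger $\theta<1$. So assume $\nu(f)=0$.

By (H), $\lambda(0)=1$. Write $\lambda=e^\Lambda$ with $\Lambda(0)=0$, and assume $|\lambda|\ge\theta^{1/2}$. Since $|\varphi_{n+1}-\lambda\varphi_n|\le C\theta^n$, the holomorphic functions $\varphi_n/\lambda^n$ converge uniformly. They all equal $1$ at $0$. On a smaller ball we therefore have
$$\log\varphi_n(z)=n\Lambda(z)+O(1)\tag{3}$$
uniformly in $n$, for the holomorphic logarithm vanishing at $0$. Thus $\Lambda$ is real on $\mathbb R^d$. Cauchy's estimates give $\nabla\Lambda(0)=0$ and $\operatorname{Cov}(S_n)=n\Sigma+O(1)$, where $\Sigma=\Lambda''(0)$.

Suppose $\Sigma v=0$. Then $v\cdot S_n$ is bounded in $L^2$, so $|\varphi_n(itv)-1|\le1/2$ for all $n$ and all small real $t$. By (3), $\Lambda(itv)=0$ for these $t$. Hence $\Lambda$ vanishes near $0$ on $\mathbb Cv$, and (3) gives $\sup_n\nu(e^{c|v\cdot S_n|})<\infty$. A union bound and Borel–Cantelli now give all the assertions in the direction $v$, with zero Gaussian part. This includes the chain, because $\sum_{i=1}^nf(Y_i)$ has the law of $S_n$.

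Condition (H) passes to linear images of $f$. So we may assume $\Sigma=I$. We may then also assume that $|\Lambda(z)|\le|z|^2$ for $|z|\le\delta$, and that $|\lambda(it)|\le1$ for real $|t|\le\delta$.

**Step 2: reduction to independent vectors.** Apply Lemma 6 to $\Psi(z)=\Lambda(z)-\frac14z\cdot z$, and let $\mu=H_L*N(0,\frac L2I)$. The log-Laplace transform of $\mu$ satisfies
$$\psi_L(z)=L\Lambda(z)+O(e^{-cL})\qquad(|z|\le\delta).\tag{4}$$

Use Lemma 4 with $N=D=L$ and $s^2=L$. For $|t|\le\delta$, (H) and (4) give
$$\|u_{2L}(it)-\hat\mu(t)u_L(it)\|_1\le C\sum_{k\ge L}\theta^k+|\lambda(it)^L-\hat\mu(t)|\le Ce^{-cL}.$$
For $|t|>\delta$ this norm is at most $2$, and the Gaussian weight has integral $O(e^{-cL})$ over that region. By (3), (4) and Chernoff's bound,
$$\max_{k\le2L}\nu(|S_k|>L/3)+\mathbb P(|\xi|>L/3)+\mathbb P(|U|>L/3)\le Ce^{-cL}.\tag{5}$$
Therefore $\varepsilon\le Ce^{-cL}$, and
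$$\mathbb P\Big(\max_{k\le m}\Big|S_{kL}-\sum_{i\le k}\xi_i\Big|>2L\Big)\le Cme^{-cL}.\tag{6}$$

**Step 3: Gaussian approximation.** By (4) and Cauchy's estimates, $\mu$ has mean $e_L=O(e^{-cL})$ and covariance $\Gamma_L=LI+O(e^{-cL})$. Also, the third derivatives of $\psi_L$ are $O(L)$ on $|z|\le\delta/2$.

It follows that the law of $\xi_i'=\Gamma_L^{-1/2}(\xi_i-e_L)$ lies in $\mathcal A_d(C/\sqrt L)$. It has a Gaussian convolution factor with covariance $\frac L2\Gamma_L^{-1}\ge I/4$. For large $L$ and $3\le m\le e^L$, Theorem GZ and Markov's inequality give
$$\mathbb P\Big(\sqrt L\max_{k\le m}\Big|\sum_{i\le k}(\xi_i'-G_i)\Big|>CL\Big)\le e^{-L}.$$
In addition, $\mathbb E\sum_{i\le m}|\xi_i-\sqrt L\,\xi_i'|\le Cme^{-cL}$.

Using fresh randomness, write each $\sqrt L\,G_i$ as the sum of $L$ consecutive terms of an i.i.d. $N(0,I)$ sequence. Fluctuations inside the blocks are controlled by (5), its Gaussian analogue and a union bound. Together with (6), this gives a block coupling of length $mL$ whose error satisfies
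$$\mathbb P(\Delta>CL)\le Cme^{-2c_0L}$$
for some $c_0\in(0,1/2)$. Take $m=\lceil e^{c_0L}\rceil$. For every large $L$ we obtain a block coupling of length at least $e^{c_0L}$ with
$$\mathbb P(\Delta>CL)\le Ce^{-c_0L}.$$

**Step 4: conclusion.** Taking $L=\lceil Bc_0^{-1}\log n\rceil$ gives the bound for fixed $n$.

For the almost sure statement, apply Lemma 5 with $L=2^j$, $j\ge j_0$. By Borel–Cantelli, $E_{t_J}=O(2^J)$ a.s. If $t_{J-1}<n\le t_J$, then $\log n\ge c_02^{J-1}$. Hence $E_n=O(\log n)$ a.s. ∎

## 4. Proofs of Theorem 1(b) and Corollary 3

Let $\mathcal B$ be a Banach space of functions that contains the constants and embeds continuously in $L^1(\nu)$. Suppose that
$$\|K^ng-\nu(g)\|_{\mathcal B}\le C\rho^n\|g\|_{\mathcal B}.\tag{7}$$
Suppose also that $f$ is bounded and that multiplication by each of its coordinates is a bounded operator on $\mathcal B$.

Then $K_zg=K(e^{z\cdot f}g)$ is a holomorphic family of operators, and $u_n(z)=K_z^n1$. Analytic perturbation of a simple isolated eigenvalue (see [HH]) gives $K_z^n=\lambda(z)^n\Pi_z+O(\theta^n)$ uniformly for small $z$, with $\lambda$ holomorphic and $\theta<1$. This implies (H).

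**Proof of Theorem 1(b).** Use the norm $\|g\|_\infty+\operatorname{var}g$. The conditions above follow from (G) and the elementary inequalities
$$\|g-\nu(g)\|_\infty\le\operatorname{var}g,\qquad\operatorname{var}(gh)\le\|g\|_\infty\operatorname{var}h+\|h\|_\infty\operatorname{var}g.\tag{8}$$
Theorem 2 applies. ∎

**Proof of Corollary 3.** The system is a factor of a Young tower $\{(y,\ell):0\le\ell<\tau(y)\}$ over a full-branch Gibbs–Markov map, and the return time $\tau$ has an exponential moment. It suffices to work on the tower.

Give each cell (a partition element at a fixed level) the metric $\beta^{s(y,y')}$, where $s$ is the separation time of the induced map. For $\beta<1$ close to $1$, the lift of $f$ is bounded and uniformly Lipschitz on cells.

Suppose first that $\gcd\tau=1$, so that the tower is mixing [Y2]. Put $W(y,\ell)=e^{\eta\ell}$ with $\eta>0$ small, and
$$\|g\|_{\mathcal B}=\sup_{\text{cells}}W^{-1}\big(\sup|g|+\operatorname{Lip}g\big).$$
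Multiplication by $f$ is bounded on $\mathcal B$. Property (7) is Young's spectral gap [Y1]; we recall the argument for this choice of metric.

Let $\tilde Kg$ equal $\beta Kg$ on the base and $Kg$ elsewhere. Exponential tails and bounded distortion give $\tilde KW\le e^{-\eta}W$ for small $\eta$. Bounded distortion also gives, on each cell,
$$K^n|g|\le C\|g\|_1+C\|g\|_{\mathcal B}\tilde K^nW,\qquad \operatorname{Lip}(K^ng)\le C\sup\big(K^n|g|+\|g\|_{\mathcal B}\tilde K^nW\big).$$
Hence $\|K^ng\|_{\mathcal B}\le Ce^{-\eta n}\|g\|_{\mathcal B}+C\|g\|_1$. The unit ball of $\mathcal B$ is relatively compact in $L^1$, so $K$ is quasi-compact [HH]. Mixing then gives (7), and Theorem 2 applies.

Now suppose $\gcd\tau=q>1$. The $q$-th iterate, restricted to the levels divisible by $q$, is a tower with return time $\tau/q$. The previous case applies to the observable $S_qf$ on this tower. The map $(y,\ell)\mapsto(y,q\lfloor\ell/q\rfloor)$ sends the invariant measure to that of the new tower, and changes Birkhoff sums by $O(1)$. Splitting each Gaussian vector into $q$ i.i.d. summands costs $O(\sqrt{\log n})$ a.s. ∎

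## 5. Proof of Theorem 1(a)

There is now no analytic family of operators. We replace the leading eigenfunction by an approximate one, and Lemma 6 by the matching of finitely many cumulants.

### 5.1 Monotone functions

Call $g$ *elementary* if it is nonnegative, monotone on an interval and null elsewhere. By splitting into positive and negative parts and doubling $B$, we may take all $g_\ell$ in the definition of $\mathrm{Mon}^c_p$ to be elementary. If $g$ is elementary, so are $g1_{g\le M}$ and $g1_{g>M}$.

By (G) and (8), $\|K^k1_I-\nu(I)\|_\infty\le C\rho^k$ for all intervals $I$. The covariance inequality [DGM, Lemma 5.2], restated as [CM, Lemma 4.3], then gives for elementary $g$
$$\|K^kg-\nu(g)\|_a\le C\rho^{k(1-1/a)}\|g\|_a\qquad(1<a<\infty).\tag{9}$$

**Lemma 7.** *For elementary $g$ and every integer $r\ge2$,*
$$\|S_kg\|_r\le C_r\big(k\|g\|_{r-1}+k^{1/r}\|g\|_r\big).$$

*Proof.* Fix $0\le i_1\le\dots\le i_r<k$, and let $h=i_{l+1}-i_l$ be the largest gap. For $y_1,\dots,y_r>0$, the sets $I_a=\{g>y_a\}$ are intervals. Put
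$$A=\bigcap_{a\le l}T^{-i_a}I_a,\qquad A'=\bigcap_{a>l}T^{-i_a}I_a.$$
By (G) and (8), the function $K^{i_l}1_A=1_{I_l}K^{i_l-i_{l-1}}(\cdots K^{i_2-i_1}1_{I_1})$ has variation at most $C_r$. So $K^{i_{l+1}}1_A\le\nu(A)+\vartheta$, where $\vartheta=C_r\rho^h$. It follows that
$$\nu(A\cap A')\le\nu(A)\nu(A')+\min\{\nu(I_1),\dots,\nu(I_{r-1}),\vartheta\nu(I_r)\}.$$

Integrate over $y_1,\dots,y_r$. By Hölder's inequality, the first term contributes at most $\|g\|_{r-1}^r$. Let $Q(u)=\mathrm{Leb}\{y>0:\nu(g>y)>u\}$ be the decreasing rearrangement of $g$. The second term contributes
$$\int_0^\infty Q(u)^{r-1}Q(u/\vartheta)\,du\le\vartheta^{1/r}\|g\|_r^r.$$
Thus $\nu(\prod_a g\circ T^{i_a})\le\|g\|_{r-1}^r+C_r\rho^{h/r}\|g\|_r^r$. At most $k(h+1)^{r-1}$ tuples have largest gap $h$. Summing over all tuples proves the lemma. ∎

### 5.2 Truncation

Put $[g]=\sum_{k\ge0}\|K^kg-\nu(g)\|_2$. On functions with $[g]<\infty$, the limit
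$$\sigma(g)=\lim n^{-1/2}\|S_ng-n\nu(g)\|_2$$
exists, is a seminorm, and is at most $\sqrt2\,[g]$. By (9), $[g]\le C\|g\|_2$ for elementary $g$.

Let $f=\lim f_i$ in $L^p$, where $f_i=\sum_\ell a_{i\ell}g_{i\ell}$ is as in the definition of $\mathrm{Mon}_p^c$. By (9), $\|K^kf_i-\nu(f_i)\|_p\le C\rho^{k/2}$ uniformly in $i$, and the same bound holds for $f$. Dominated convergence gives $[f-f_i]\to0$. Write $\bar f=f-\nu(f)$ and $\sigma=\sigma(f)$.

Suppose $\sigma=0$. Let $h=\sum_{k\ge1}K^k\bar f\in L^p$ and $e=\bar f+h-h\circ T$. Then $Ke=0$, so the functions $e\circ T^k$ are orthogonal and $\|e\|_2=\sigma=0$. The centered sums are therefore $h\circ T^n-h$ for the map and $h(Y_0)-h(Y_n)$ for the chain. Both are $o(n^{1/p})$ a.s. by Borel–Cantelli.

From now on assume $\sigma>0$. Put $r=\lfloor p\rfloor+1$, so that $r-1\le p<r$. At scale $j$ write
$$n=2^j,\qquad M=n^{1/p}.$$

**Lemma 8.** *There are a summable sequence $(w_j)$ and centered functions $F=F_j$ with $\|F\|_p\le C$ and $\operatorname{var}F\le2M$, such that*
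$$n\|\bar f-F\|_1\le w_jM,\qquad n(\sigma-\sigma(F))^2\le w_jM^2,\tag{10}$$
$$\big\|S_k|F|\big\|_r^r\le C\big(k^r+kw_jM^r/n\big)\qquad(k\ge1).\tag{11}$$

*Proof.* Let $\omega_j(g)=n\,\nu(\min\{(g/M)^2,(g/M)^r\})$. Since $2<p<r$, summing two geometric series gives $\sum_j\omega_j(g)\le C\|g\|_p^p$.

Put $w_{ij}=\sum_\ell|a_{i\ell}|\,\omega_j(g_{i\ell})$. By Fatou's lemma, $\sum_j\liminf_iw_{ij}<\infty$. For each $j$ choose $i=i(j)$ such that
$$w_{ij}\le\liminf_{i'}w_{i'j}+2^{-j},\qquad\|f-f_i\|_1+[f-f_i]\le2^{-j}.$$
Let $F$ be $\sum_\ell a_{i\ell}\,g_{i\ell}1_{g_{i\ell}\le M}$ minus its mean. The bounds on $\|F\|_p$ and $\operatorname{var}F$ are immediate.

For elementary $g$, each of the three quantities
$$nM^{-1}\|g1_{g>M}\|_1,\qquad nM^{-2}\|g1_{g>M}\|_2^2,\qquad nM^{-r}\|g1_{g\le M}\|_r^r$$
is at most $\omega_j(g)$. Take $w_j=C(w_{i(j)j}+M^{-1})$, which is summable. The first two quantities give (10), using $\sigma(g1_{g>M})\le C\|g1_{g>M}\|_2$ and Jensen's inequality. The third gives (11), by Lemma 7, Minkowski's and Jensen's inequalities, and $r-1\le p$. ∎

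In particular $\sigma(F_j)\to\sigma$. For the rest of this section, $S_k$, $u_k$ and $\varphi_k$ refer to $F$, and the last two are evaluated at $z=it$.

### 5.3 An approximate eigenfunction

**Lemma 9.** *For large $j$ there is an integer $N$, with $cj\le N\le Cj$ and $\rho^N\le n^{-6}$, such that for all $|t|\le M^{-1/2}$*
$$|\varphi_N|\ge\tfrac12,\qquad\|u_{N+1}-\lambda u_N\|_\infty\le n^{-2},\qquad\text{where }\lambda=\varphi_{N+1}/\varphi_N.$$

*Proof.* Let $\mathcal Lg=K(e^{itF}g)$, so that $\mathcal L^kg=K^k(e^{itS_k}g)$ and $u_k=\mathcal L^k1$. We have $|u_k|\le1$ and $\operatorname{var}u_{k+1}\le C(\operatorname{var}u_k+2M)$. Hence $\operatorname{var}u_k\le MC_1^k$ for a constant $C_1\ge1$.

If $\nu(g)=0$, then (G) and (8) give
$$\begin{aligned}\|\mathcal L^kg\|_1&\le\|K^kg\|_1+\|(e^{itS_k}-1)g\|_1\le C\rho^k\operatorname{var}g+Ck|t|\,\|g\|_\infty,\\ \|\mathcal L^kg\|_\infty&\le\big\|K^k|g|\big\|_\infty\le\|g\|_1+C\rho^k\operatorname{var}g.\end{aligned}\tag{12}$$

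Put $J=6r$ and fix an integer $A\ge2$ with $\rho^{A-1}C_1^2e^{J+2}\le1$. For $0\le i\le2J$ let
$$N_i=A^i\lceil\log M\rceil,\qquad g_i=u_{N_i+1}-\frac{\varphi_{N_i+1}}{\varphi_{N_i}}\,u_{N_i}.$$
Since $|\varphi_k-1|\le Ck|t|$, we have $|\varphi_{N_i}|\ge1/2$ for large $j$. Therefore
$$\nu(g_i)=0,\qquad\|g_i\|_\infty\le3,\qquad\operatorname{var}g_i\le3MC_1^{N_i+1}.$$
With $k_i=N_{i+1}-N_i$, the choice of $A$ gives $\rho^{k_i}\operatorname{var}g_i\le M^{-J}$.

Directly from the definitions,
$$g_{i+1}=\mathcal L^{k_i}g_i-\frac{\nu(\mathcal L^{k_i}g_i)}{\varphi_{N_{i+1}}}\,u_{N_{i+1}}.$$
So $\|g_{i+1}\|_a\le3\|\mathcal L^{k_i}g_i\|_a$ for $a=1,\infty$. Now (12) gives
$$\|g_{i+1}\|_1\le C\big(M^{-J}+M^{-1/2}(\log M)\|g_i\|_\infty\big),\qquad\|g_{i+1}\|_\infty\le C\big(\|g_i\|_1+M^{-J}\big).$$
Alternating these two bounds $J$ times yields, for large $j$,
$$\|g_{2J}\|_\infty\le C(\log M)^JM^{-J/2}\le n^{-2}.$$
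Take $N=N_{2J}$. The choice of $A$ also gives $\rho^N\le M^{-J}\le n^{-6}$. ∎

The operator $\mathcal L$ is a contraction of $L^1$, and $\|u_N\|_1\ge1/2$. So Lemma 9 implies $|\lambda|\le1+2n^{-2}$. Iterating the lemma gives
$$\|u_{N+k}-\lambda^ku_N\|_1\le C/n\qquad(k\le n,\ |t|\le M^{-1/2}).\tag{13}$$

### 5.4 The law of the independent increments

Put $R=N^7$ and $L=N^{8r}$. Both grow polynomially in $j$.

**Lemma 10.** *For large $j$ there is a random variable $\zeta$ with $|\zeta|\le C\sqrt R$ and the following property. Let $\mu$ be the law of the sum of $\zeta$ and an independent copy of $S_{N+L-R}$. Then $\mu$ is centered, has variance $L\sigma(F)^2+O(1/n)$, and*
$$\|u_{N+L}-\hat\mu(t)u_N\|_1\le C\big(n^{-1}+N^{5p}|t|^p\big)\qquad(|t|\le M^{-1/2}).\tag{14}$$

*Proof.* We have $|\nu(F\cdot F\circ T^i)|\le CM\rho^i$. Hence, with $b_F=2\sum_{i\ge1}i\,\nu(F\cdot F\circ T^i)$,
$$\operatorname{Var}S_k=k\sigma(F)^2-b_F+O(M\rho^k).\tag{15}$$

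Let $\kappa_k(\cdot)$ denote the $k$-th cumulant. We want $\zeta$ to have the cumulants
$$c_k=R\big(\kappa_k(S_{N+1})-\kappa_k(S_N)\big)-\kappa_k(S_N),\qquad1\le k\le r-1.$$
Here $c_1=0$. Since $\|S_N\|_p$ and $\|S_{N+1}\|_p$ are $O(N)$, we have $c_k=O(RN^k)$. By (15), $c_2\sim R\sigma^2$. So for $3\le k\le r-1$,
$$c_k/c_2^{k/2}=O(N^{7-5k/2})\to0.$$
The formal moments of orders $0,\dots,r-1$ determined by the normalized cumulants $c_k/c_2^{k/2}$ therefore converge to the standard Gaussian moments.

Gauss–Hermite quadrature represents these Gaussian moments by strictly positive weights on $r$ fixed nodes. The Vandermonde matrix of the nodes is invertible, so all nearby moment vectors are also represented by positive weights on the same nodes. Scaling by $\sqrt{c_2}$ gives $\zeta$.

By (15), the variance of $\mu$ is
$$\operatorname{Var}S_{N+L-R}+c_2=L\sigma(F)^2+O(RM\rho^N)=L\sigma(F)^2+O(1/n).$$

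If $\|W\|_p\le a$ and $a|t|\le1/2$, Taylor's formula gives
$$\log\mathbb Ee^{itW}=\sum_{k=1}^{r-1}\kappa_k(W)\frac{(it)^k}{k!}+O\big((a|t|)^p\big).$$
Apply this to $S_N$, $S_{N+1}$ and $\zeta$. In the expression $\log\mathbb Ee^{it\zeta}+\log\varphi_N-R\log\lambda$ the polynomial terms cancel. What remains is $O((RN^p+R^{p/2})|t|^p)=O(N^{5p}|t|^p)$, which tends to zero. Thus
$$\varphi_N\,\mathbb Ee^{it\zeta}=\lambda^R+O(N^{5p}|t|^p).$$
By (13), $\varphi_{N+L-R}=\lambda^{L-R}\varphi_N+O(1/n)$. Hence $\hat\mu(t)=\lambda^L+O(n^{-1}+N^{5p}|t|^p)$. A second use of (13) gives (14). ∎

### 5.5 Conclusion

We use Sakhanenko's theorem ([Sa]; see also [Sh]): *for $r>2$, independent centered real variables $\xi_i$ can be coupled with independent centered Gaussian variables $G_i$ of the same variances so that*
$$\mathbb E\max_{k\le m}\Big|\sum_{i\le k}(\xi_i-G_i)\Big|^r\le C_r\sum_{i\le m}\mathbb E|\xi_i|^r.$$

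Apply Lemma 4 to $F$, with $N,L,\mu$ as above and
$$m=\lceil n/L\rceil,\qquad s=M/j,\qquad D=M.$$
By (11) and the definition of $\mu$,
$$\sum_j\frac m{M^r}\Big(\big\|S_{2L}|F|\big\|_r^r+\mathbb E|\xi|^r\Big)\le C\sum_j\big(n^{1-r/p}L^{r-1}+w_j\big)<\infty.\tag{16}$$
Also $\mathbb P(|U|>\eta M)\le2e^{-\eta^2j^2/2}$. So for every $\eta>0$,
$$\sum_jm\,\mathbb P\big(|U|+S_{2L}|F|+|\xi|>\eta M\big)<\infty.\tag{17}$$

To bound the integral term of $\varepsilon$, use (14) for $|t|\le M^{-1/2}$ and the trivial bound $2$ elsewhere. That term is at most
$$C\frac Ms\big(n^{-1}+N^{5p}s^{-p}+e^{-s^2/(4M)}\big)\le Cj^{6p+1}/n.$$
After multiplication by $m$ it is $O(j^{6p+1-8r})=O(j^{-3})$. With (17), this gives $\sum_jm\varepsilon<\infty$.

Couple the resulting $\xi_i$ with Gaussian variables $G_i$ by Sakhanenko's theorem. Let $v$ be their common variance, and put $G_i'=\sigma\sqrt{L/v}\,G_i$. Split each $G_i'$ into $L$ i.i.d. $N(0,\sigma^2)$ summands $Z_k$. This is a block coupling for $\bar f$, of length $mL\in[2^j,2^{j+1}]$.

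Its error $\Delta_j$ is at most the sum of the five terms below. For each term and every $\eta>0$, the probability of exceeding $\eta M$ is summable in $j$.

1. The truncation error $S_{mL}|\bar f-F|$. Its mean is at most $2w_jM$ by (10).
2. The error $\max_{k\le m}|S_{kL}-\sum_{i\le k}\xi_i|$. Use Lemma 4, the bound $\sum_j m\varepsilon<\infty$, and (17).
3. The error $\max_{k\le m}|\sum_{i\le k}(\xi_i-G_i)|$. Use Sakhanenko's bound and (16).
4. The error $\max_{k\le m}|\sum_{i\le k}(G_i-G_i')|$. By Lemma 10 and (10), the total variance is $m(\sqrt v-\sigma\sqrt L)^2\le C(w_jM^2+1)$. Use Kolmogorov's inequality.
5. The fluctuations inside blocks of length $L$. For $F$, use (17). For the Gaussian sums, they are at most $L\max_{k<mL}|Z_k|$, and $M/L$ grows exponentially in $j$.

The coupling does not depend on $\eta$. Lemma 5 and Borel–Cantelli give $\Delta_j'=o(2^{j/p})$ a.s., and hence $E_{t_J}=o(2^{J/p})$ a.s. Since $t_{J-1}\ge2^{J-1}$, this proves Theorem 1(a) for the map and for the chain. ∎

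## 6. Optimality

The arguments here adapt the classical ones for i.i.d. sums. Part (a) is the Erdős–Rényi and Bártfai argument.

**Proposition 11.** *(a) If $f$ is real and bounded, with asymptotic variance $\sigma^2>0$, then every coupling satisfies $\liminf E_n/\log n>0$ a.s.*

*(b) Assume* (G), *let $\nu$ be nonatomic, and let $p>2$. For every positive sequence $a_n=o(n^{1/p})$, some $f\in\mathrm{Mon}^c_p$ fails the ASIP with rate $O(a_n)$.*

*Proof.* (a) Put $B=\|f-\nu(f)\|_\infty$. A sum of $k$ of the $Z_i$ exceeds $(B+1)k$ with probability at least $e^{-C_2k}$, for some constant $C_2$. Take $k=\lfloor(\log n)/(2C_2)\rfloor$.

The probability that none of $\lfloor n/k\rfloor$ disjoint blocks has such a sum is at most $\exp(-\lfloor n/k\rfloor n^{-1/2})$, which is summable. The centered Birkhoff sum over any block is at most $Bk$. So almost surely $2E_n\ge k$ for all large $n$.

(b) We may assume $a_n\ge\log n$. The ASIP with rate $O(a_n)$ would then force $\max_{i<n}|f\circ T^i|=O(a_n)$ a.s.

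Choose $n_k\uparrow\infty$ with $a_{n_k}\le4^{-k}n_k^{1/p}$, and intervals $I_k=[0,x_k]$ with $\nu(I_k)=1/n_k$. Let
$$f=\sum_{k\ge1}2^{-k}n_k^{1/p}1_{I_k},$$
redefined to be zero on the null interval $\bigcap I_k$. This function is elementary and $\|f\|_p\le1$.

The variable $S_{n_k}1_{I_k}$ has mean $1$, and its second moment is bounded by Lemma 7. By Cauchy–Schwarz it is positive with probability at least some $c>0$. So with probability at least $c$ we have $\max_{i<n_k}f\circ T^i\ge2^ka_{n_k}$ for infinitely many $k$. This rules out the rate $O(a_n)$. ∎

Unlike in the i.i.d. case, an exponential moment does not suffice for the rate $O(\log n)$, even for monotone $f$. Take the doubling map and $f(x)=-\log x$. Almost surely, for large $n$, the first $n$ binary digits contain a run of $k=\lfloor\frac12\log_2n\rfloor$ zeros. The sum of $f$ along this run is at least $(\log2)k^2/2$, whereas the corresponding Gaussian sum is $O(k\sqrt{\log n})$. Hence $E_n\ge c(\log n)^2$ eventually.

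## References

Theorem numbers for [CM], [CDKM], [DGM] and [GZ] refer to the arXiv versions.

[BLW] I. Berkes, W. Liu, W. B. Wu, *Komlós–Major–Tusnády approximation under dependence*, Ann. Probab. 42 (2014).

[BP] I. Berkes, W. Philipp, *Approximation theorems for independent and weakly dependent random vectors*, Ann. Probab. 7 (1979).

[Br] A. Broise, *Transformations dilatantes de l'intervalle et théorèmes limites*, Astérisque 238 (1996).

[CDKM] C. Cuny, J. Dedecker, A. Korepanov, F. Merlevède, *Rates in almost sure invariance principle for quickly mixing dynamical systems*, arXiv:1811.09094.

[CDM] C. Cuny, J. Dedecker, F. Merlevède, *On the Komlós, Major and Tusnády strong approximation for some classes of random iterates*, arXiv:1706.08282; *An alternative to the coupling of Berkes–Liu–Wu for strong approximations*, arXiv:1707.07957.

[CM] C. Cuny, F. Merlevède, *Strong invariance principles with rate for "reverse" martingales and applications*, arXiv:1209.3677.

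[DGM] J. Dedecker, S. Gouëzel, F. Merlevède, *The almost sure invariance principle for unbounded functions of expanding maps*, ALEA 9 (2012); arXiv:1108.5292.

[Go] S. Gouëzel, *Almost sure invariance principle for dynamical systems by spectral methods*, Ann. Probab. 38 (2010).

[GZ] F. Götze, A. Yu. Zaitsev, *Multidimensional Hungarian construction for vectors with almost Gaussian smooth distributions*, in Asymptotic Methods in Probability and Statistics with Applications, Birkhäuser (2001); arXiv:1402.1420.

[HH] H. Hennion, L. Hervé, *Limit Theorems for Markov Chains and Stochastic Properties of Dynamical Systems by Quasi-Compactness*, Lecture Notes in Math. 1766 (2001).

[KMT] J. Komlós, P. Major, G. Tusnády, *An approximation of partial sums of independent RV's, and the sample DF*, I and II, Z. Wahrsch. Verw. Gebiete 32 (1975) and 34 (1976).

[Ko] A. Korepanov, *Rates in almost sure invariance principle for dynamical systems with some hyperbolicity*, arXiv:1703.09176.

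[KW] S. Karmakar, W. B. Wu, *Optimal Gaussian approximation for multiple time series*, Statist. Sinica 30 (2020).

[Ma] P. Major, *The approximation of partial sums of independent RV's*, Z. Wahrsch. Verw. Gebiete 35 (1976).

[MR] F. Merlevède, E. Rio, *Strong approximation for additive functionals of geometrically ergodic Markov chains*, Electron. J. Probab. 20 (2015).

[Ry] M. Rychlik, *Bounded variation and invariant measures*, Studia Math. 76 (1983).

[Sa] A. I. Sakhanenko, *Estimates in an invariance principle*, Trudy Inst. Mat. (Novosibirsk) 5 (1985).

[Sh] Q.-M. Shao, *Strong approximation theorems for independent random variables and their applications*, J. Multivariate Anal. 52 (1995).

[Y1] L.-S. Young, *Statistical properties of dynamical systems with some hyperbolicity*, Ann. of Math. 147 (1998).

[Y2] L.-S. Young, *Recurrence times and rates of mixing*, Israel J. Math. 110 (1999).
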